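# Mordell–Weil ranks in $p$-adic Lie towers of complex function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety over a complex function field, none of whose isogeny factors has potentially good reduction everywhere. We prove that $A$ has finite rank over the $p$-power division field of any abelian variety, and more generally over every $p$-adic Lie extension with enough geometric Sen operators. For a set of primes of positive density we also treat families over complete curves that have irreducible monodromy and a fibre defined over $\overline{\mathbb Q}$.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Frequencies of admissible representations. 4. Horizontal subbundles attached to points of high level. 5. Non-vanishing of Sen operators.

## 1. Introduction

Fix a prime $p$. This paper concerns the growth of Mordell–Weil groups in non-abelian $p$-adic analytic towers of complex curves. We show that infinite rank forces a component of the geometric Sen operator of the tower to vanish, and we deduce finiteness of the rank for large classes of towers. The proof uses geometric Sen theory [Pan, RC1], the $p$-adic Riemann–Hilbert correspondence [LZ, DLLZ] and the distribution algebras of [ST].

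### 1.1. Main results

Let $K$ be the function field of a complex curve. A *$p$-adic Lie extension* $K_\infty/K$ is a Galois extension, ramified at finitely many places, whose group $G$ is a compact $p$-adic Lie group. We write $\mathfrak g=\operatorname{Lie}G$. The following is the geometric counterpart of Mazur's problem on ranks in towers of number fields.

**Question 1.1.1.** Let $A/K$ be an abelian variety with no isotrivial isogeny factor. Is $A(K_\infty)\otimes\mathbb Q$ finite dimensional?

Some hypothesis on $A$ is needed: by modularity, an elliptic curve over $\mathbb Q$ acquires infinite rank in a $p$-power tower of modular curves.

Shioda [Sh] showed that the universal elliptic curve has rank zero over the modular tower. Stiller [St] and Fastenberg [Fas] bounded the rank of particular elliptic curves over the fields $\mathbb C(t^{1/n})$, and Silverman [Si] studied unramified abelian towers. Ellenberg [El] took up the problem for general $p$-adic Lie towers. He obtained bounds that are linear in the degree, and finiteness in Kummer towers under a large image hypothesis. Pacheco [Pac] extended his method to abelian varieties. The recent preprint [MW] treats abelian extensions, and proves in particular that the Mordell–Weil group of any abelian variety stabilizes in a Kummer tower. We are not aware of a general finiteness theorem for non-abelian $\mathfrak g$.

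**Definition 1.1.2.** We call $A$ *degenerate* if no non-zero isogeny factor of $A_{\overline K}$ has potentially good reduction at every place.

Every non-isotrivial elliptic curve is degenerate. So is every semistable abelian variety over $\mathbb C(t)$ without constant factor.

**Theorem 1.1.3** (§5.2). *Let $A/K$ be degenerate and let $B/K$ be any abelian variety. For every prime $p$, the group $A(K(B[p^\infty]))$ has finite rank.*

Here $B$ may have good reduction everywhere, so this includes unramified towers with semisimple group. More generally, let $\mathfrak s$ be a non-abelian simple quotient of $\mathfrak g$.

- We call $\mathfrak s$ *ramified* if the Lie algebra of some inertia group has non-zero image in $\mathfrak s$.
- We say that $\mathfrak s$ *comes from an abelian variety* if the field cut out by the adjoint action on $\mathfrak s$ lies in $K'(B[p^\infty])$, for some finite $K'/K$ and some abelian variety $B/K'$.

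**Theorem 1.1.4** (§5.2). *Suppose that every non-abelian simple quotient of $\mathfrak g$ is ramified or comes from an abelian variety. Then $A(K_\infty)$ has finite rank for every degenerate $A$.*

The hypothesis is empty when $\mathfrak g$ is solvable. Our third result allows $A$ to have good reduction everywhere. We call the monodromy of $A$ *strongly irreducible* if every finite index subgroup of the monodromy group acts irreducibly on $H_1(A,\mathbb C)$.

**Theorem 1.1.5** (§5.2). *Suppose that $A$ has strongly irreducible monodromy, and that some smooth fibre of $A$ is defined over $\overline{\mathbb Q}$. Then, for all $p$ in a set of primes of positive density, $A$ has finite rank over every $p$-adic Lie extension as in Theorem 1.1.4.*

We turn to the ingredients. Each isomorphism $\iota:\mathbb C\simeq\overline{\mathbb Q}_p$ makes the tower $p$-adic analytic. The tower then has a geometric Sen operator $\theta_\iota$, which is a $\mathfrak g$-valued differential form at infinite level. If $A(K_\infty)$ has infinite rank, the characters through which deep subgroups of $G$ act on it accumulate at a non-zero linear form $\ell$ on $\mathfrak g$. We call $\ell$ a *limit frequency*. It does not depend on $\iota$.

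**Theorem 1.1.6** (Theorem 4.3.1). *Let $A$ be geometrically simple and degenerate. If $\ell$ is a limit frequency of $A(K_\infty)$, then $\ell(\theta_\iota)=0$ for every $\iota$.*

Suppose instead that $\ell(\theta)\ne0$. The $p$-adic completion of $A(K_\infty)$ is an admissible representation of $G$. We prove that a point $P$ of high level and frequency $\ell$ can be written as $\theta v$, with $v$ a locally analytic vector, on the region where $\ell(\theta)$ is not too small (Proposition 3.2.1). Lifting $v$ to the Kummer extension and applying $\theta$ gives distinguished lifts of $P$. Their derivatives span a non-zero horizontal subbundle of the de Rham homology of $A$, which near a degenerate fibre lies in the part coming from the formal group. The maximum principle assembles these subbundles into a global one, and this contradicts the structure of the monodromy.

**Remark 1.1.7.** Several ideas come from earlier work. That Sen operators kill locally analytic vectors is due to Berger–Colmez [BC] and Pan [Pan]. For the regular representation, surjectivity of a nowhere vanishing Sen operator is the Poincaré lemma used in [Pan] and by Rodríguez Camargo in [RC2, §6.2]. Proposition 3.2.1 is a substitute for it in an arbitrary admissible representation. Limit frequencies are modelled on Howe's wave front sets [Ho]. The local condition in §4.1 is of Greenberg's type [Gr], and Lemma 2.4.2 is a form of Manin's theorem of the kernel [Ma].

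**Remark 1.1.8.** We do not settle Question 1.1.1 in full. We cannot rule out a non-trivial unramified semisimple tower with $\theta_\iota=0$ for all $\iota$. Among abelian varieties with potentially good reduction everywhere, we treat only those of Theorem 1.1.5. Also, finite rank cannot be improved to finite generation, as one sees by adjoining all $p$-power division points of a section.

### 1.2. Overview of the paper

Section 2 recalls geometric Sen theory and the de Rham realization of a point. Section 3 is representation theory: it constructs limit frequencies and proves the surjectivity statement. Section 4 proves Theorem 1.1.6. Section 5 shows that the towers above have enough Sen operators and deduces the main results.

## 2. Preliminaries

This section fixes notation and collects the input from $p$-adic Hodge theory.

### 2.1. Set up

Let $X$ be a smooth curve with function field $K$ and smooth compactification $\overline X$. We may shrink $X$, pass to finite extensions of $K$, and replace $A$ by its simple factors up to isogeny. We therefore assume the following.

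- The group $G$ is uniform, with Lie lattice $\mathfrak L$. We put $G_n=\exp(p^n\mathfrak L)$ and give $\mathfrak g$ the norm with unit ball $\mathfrak L$.
- The extension $K_\infty$ corresponds to a tower of finite étale covers $X_n\to X$, with groups $G/G_n$ and limit $X_\infty$.
- $A$ is a geometrically simple, non-isotrivial, principally polarized abelian scheme over $X$, with a full level structure of level at least $3$ and prime to $p$.

Each $A(X_n)$ is finitely generated, by Lang–Néron. Put $M=A(K_\infty)=\bigcup_n A(X_n)$, $T=T_pA$ and $V=T[1/p]$. Let $H$ be the relative de Rham homology of $A$. Its connection has nilpotent residues, and its filtration satisfies $\operatorname{Fil}^{-1}=H$ and $\operatorname{Fil}^1=0$.

Fix an algebraically closed, spherically complete field $C\supset\overline{\mathbb Q}_p$ with $|C^\times|=\mathbb R_{>0}$. Fix also a compatible system of roots of unity $\zeta_{p^n}$, which we use to drop Tate twists. Given $\iota$, we write $X^{\rm an}$ for the Berkovich curve over $C$. Its points are classical or of type 2.

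The local ring $\kappa(y)$ at a type 2 point is a field, with field of constants $C$. On a connected open set, an inclusion between two subbundles can be tested at a single type 2 point.

### 2.2. The geometric Sen operator

Every point of $X_n^{\rm an}$ has a connected affinoid neighbourhood $Y=\mathcal M(R)$ with a toric chart $t$. Let $\widetilde R$ be the completed ring of functions of the universal pro-finite-étale cover of $Y$. Put $R_m=R[t^{1/p^m}]$, let $R_\infty$ be the completed union of the $R_m$, and let $\Gamma\simeq\mathbb Z_p$ be its Galois group over $R$. We trivialize $\Omega^1$ by $dt/t$.

A Banach representation is called *analytic* if the action is continuous for the operator norm.

**Theorem 2.2.1** ([RC1, Theorems 2.4.4, 3.3.2 and 3.3.4]). *Let $W$ be an analytic representation of $\pi_1(Y)$.*

1. *There is an equivariant $\widetilde R$-linear operator $\theta_W$ on $W\widehat\otimes\widetilde R$. As an $\Omega^1$-valued operator it is independent of the chart, and functorial in $W$ and $Y$.*
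2. *A $G$-torsor has an equivariant element $\theta\in\mathfrak g\otimes\widetilde R$, functorial in the torsor. If $W$ is a representation of $G$, then $\theta_W$ is the action of $\theta$.*
3. *Replace $Y$ by a suitable finite étale cover and take $m\gg0$. The $p^m\Gamma$-analytic sections of $W\widehat\otimes\widehat{\mathcal O}$ over $R_\infty$ form an orthonormalizable $R_m$-module $S(W)$, with $S(W)\widehat\otimes_{R_m}\widetilde R=W\widehat\otimes\widetilde R$. On $S(W)$, the operator $\theta_W$ is the derivative of the action of $\Gamma$.*

**Lemma 2.2.2.** *Let $W$ and $W'$ be analytic. A continuous equivariant $\widetilde R$-linear surjection $W\widehat\otimes\widetilde R\to W'\widehat\otimes\widetilde R$ induces a split surjection $S(W)\to S(W')$.*

*Proof.* By almost purity, the map is surjective on sections over $R_\infty$. Applying Tate's normalized trace $R_\infty\to R_m$ shows that it is surjective on Sen modules. It splits because $S(W')$ is orthonormalizable. ∎

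**Lemma 2.2.3.** *Let $Y$ be the circle $|t|=1$. Let $\tilde y$ be a geometric point above its Gauss point, with complete field $C(\tilde y)$ and inertia group $I$.*

1. *Let $W$ be an analytic representation of an open subgroup of $\pi_1(Y)$. If a continuous functional $f$ on $W$ is fixed by an open subgroup of $I$, then $f\circ\theta_W=0$ at $\tilde y$.*
2. *For a $G$-torsor, $\theta(\tilde y)\in\mathfrak h\otimes C(\tilde y)$, where $\mathfrak h$ is the Lie algebra of the image of $I$ in $G$.*

*Proof.* (1) Let $\kappa$ be the completed maximal unramified extension of the completed residue field of the Gauss point, and let $e\in S(W)$. By Ax–Sen–Tate, $f(e)$ lies in the completion of $F(t^{1/p^\infty})$ for some finite extension $F/\kappa$. It is an analytic vector for an open subgroup of $\Gamma$.

The completion of $\kappa(t^{1/p^\infty})$ has the orthonormal basis $t^s$, for $s\in\mathbb Z[1/p]\cap[0,1)$. So the completion of $F(t^{1/p^\infty})$ is a topological direct sum of lines on which that subgroup acts through characters of finite order. An analytic vector involves only characters of bounded order, so its derivative vanishes. For the vector $f(e)$, this derivative is $f(\theta_We)$.

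(2) Apply (1) to the dual of the space of rigid analytic functions on a small open subgroup of $G$. It follows that $\theta(\tilde y)$ kills the analytic functions that are invariant under the image of $I$. The differentials of these functions at $1$ span $\mathfrak h^\perp$. ∎

**Definition 2.2.4.** Let $\mathfrak g_{\rm Sen}\subset\mathfrak g$ be the intersection of the kernels of all $\lambda\in\mathfrak g^\vee$ such that $\lambda(\theta_\iota)=0$ for every $\iota$.

By equivariance, $\mathfrak g_{\rm Sen}$ is an ideal. Its formation commutes with quotients of $G$ and with finite extensions of $K$.

### 2.3. The de Rham realization of a point

Fix $\iota$. Any finite part of our data is then defined over a finite extension of $\mathbb Q_p$. We use the following facts from [Sch, LZ, DLLZ].

- A local system on a connected smooth curve is de Rham as soon as one classical stalk is.
- The functor $D_{\rm dR}$ is exact, is strict for the filtrations, and commutes with restriction. Moreover $D_{\rm dR}(V)=H$.
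- On an algebraic curve, $D_{\rm dR}$ takes values in algebraic regular connections, and the étale–de Rham comparison holds [DLLZ, Theorem 1.1].

Let $L\subset C$ be a finite extension of $\mathbb Q_p$ and let $P\in A(X_n)\otimes L$. Kummer theory gives an extension
$$0\to V_L\to V_P\to L\to0$$
of local systems on $X_n$. It is geometrically non-split if $P\neq0$, because $A(X_n)$ is finitely generated. Its stalks are de Rham, being built from Tate modules of 1-motives.

Applying $D_{\rm dR}$ and extending coefficients along $L\to C$ gives an extension $0\to H\to H_P\to\mathcal O\to0$. Put $\omega_P=\operatorname{Fil}^0H_P$. The Hodge–Tate filtration gives a functorial surjection
$$\operatorname{HT}:V_P\otimes_L\widehat{\mathcal O}\to\omega_P\otimes\widehat{\mathcal O},$$
compatible with the projections of both sides to $\widehat{\mathcal O}$.

### 2.4. The formal group near a point

We shall work under one of two hypotheses.

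**Condition 2.4.1.** One of the following holds.

- **(I)** $A$ is degenerate. In this case let $x\in\overline X$ be a point of bad reduction.
- **(II)** $A$ has strongly irreducible monodromy and there is a point $x\in\overline X$ at which $A$ has a smooth fibre whose reduction under $\iota$ has positive $p$-rank.

The curve $\overline X$ maps to an integral toroidal compactification of the Siegel variety, which carries a semi-abelian scheme [FC]. Choose an open disc $D$ around $x$ that maps into a single residue class, with $D\setminus\{x\}\subset X$. Choose a coordinate $t$ on $D$, defined over $\overline{\mathbb Q}_p$, with $t(x)=0$ and with radius greater than $1$. Let $y_0$ be the Gauss point of $|t|=1$.

The formal group of the semi-abelian scheme is $p$-divisible. It gives an open subgroup $\widehat A\subset A^{\rm an}$ over $D\setminus\{x\}$, on which $[p]$ is finite étale and surjective. Its Tate module $T^0\subset T$ extends to a local system on the whole of $D$. Put $V^0=T^0[1/p]$ and $H^0=D_{\rm dR}(V^0)\subset H$.

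**Lemma 2.4.2.** *Assume Condition 2.4.1.*

1. *No non-zero algebraic horizontal subbundle of $H_C$ is contained in $H^0$ at $y_0$.*
2. *If $P\ne0$, then $\omega_P$ contains no non-zero horizontal subbundle of $H_P$ on any open subset of $X_n^{\rm an}$.*

*Proof.* In case (I), we first claim that the unipotent monodromy at $x$ is non-trivial on every non-zero complex subrepresentation of $H_1(A,\mathbb C)$.

The monodromy is semisimple [De]. The sum of the simple subrepresentations violating the claim is a sum of isotypic components, and is stable under $\operatorname{Aut}(\mathbb C)$. It is therefore cut out by a central idempotent of $\operatorname{End}_{\pi_1}H_1(A,\mathbb Q)$. By the theorem of the fixed part this algebra carries a Hodge structure, and its central idempotents have type $(0,0)$. So the idempotent lies in $\operatorname{End}(A)\otimes\mathbb Q$. It is not $1$, and $A$ is simple, so it is $0$. The same argument applies on finite covers of $X$.

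(1) In case (II), $H$ is irreducible and $H^0\neq H$. In case (I), the claim shows that every non-zero horizontal subbundle has non-zero nilpotent residue at $x$. On the other hand $H^0$ extends to a connection on $D$ without pole, so it is trivial near $x$.

(2) We first note that $\operatorname{Fil}^0H$ contains no non-zero algebraic horizontal subbundle over $X_n$. This is clear in case (II). In case (I), the polarization would give such a subbundle a flat definite Hermitian form. Unipotent monodromy would then act trivially on it, contrary to the claim.

Now put $\mathcal K_0=\omega_P$ and $\mathcal K_{i+1}=\ker(\mathcal K_i\to H_P/\mathcal K_i\otimes\Omega^1)$. This chain stabilizes at an algebraic horizontal subbundle $\mathcal K$, which contains every local horizontal subbundle of $\omega_P$. We have just seen that $\mathcal K\cap H=0$. So if $\mathcal K\neq0$, it splits $H_P$. The comparison theorem in degree $0$ then splits $V_P$ geometrically, and $P=0$. ∎

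## 3. Frequencies of admissible representations

This section involves no geometry. We attach a linear form on $\mathfrak g$ to an infinite dimensional smooth representation. We then show that Lie algebra elements on which the form is large act surjectively on a suitable space of analytic vectors.

### 3.1. Limit frequencies

**Definition 3.1.1.** Let $\ell\in\mathfrak L^\vee$ be primitive and let $n\ge j\ge1$. A vector $P$ has *frequency* $(\ell,j,n)$ if
$$\exp(p^n\xi)\,P=\zeta_{p^j}^{\,\ell(\xi)}\,P\qquad\text{for all }\xi\in\mathfrak L.$$
We call $\ell$ a *limit frequency* of $M$ if, for every $j$, there are arbitrarily large $n$ for which $M\otimes\mathbb Q_p(\zeta_{p^j})$ contains a non-zero vector of frequency $(\ell,j,n)$.

**Lemma 3.1.2.** *If $M$ has infinite rank, then it has a limit frequency.*

*Proof.* For infinitely many $m$, the rank of $A(X_m)$ exceeds that of $A(X_{m-1})$. For $n=m-j\geq j$ we have $G_n/G_m\simeq\mathfrak L/p^j$. Decomposing $A(X_m)$ under this abelian group produces a vector of frequency $(\ell,j,n)$ for some primitive $\ell$.

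Hence the finite set $S_j$ of primitive classes modulo $p^j$ that occur for infinitely many $n$ is non-empty. A vector of frequency $(\ell,j+1,n)$ has frequency $(\ell,j,n+1)$. So the $S_j$ form an inverse system, and any element of its limit is a limit frequency. ∎

### 3.2. Surjectivity on analytic vectors

Let $\Pi^\circ$ be a $p$-adically complete, torsion-free $\mathbb Z_p$-module with a continuous action of $G$. Assume that $(\Pi^\circ/p)^G$ is finite, so that $\Pi=\Pi^\circ[1/p]$ is an admissible Banach representation.

**Proposition 3.2.1.** *Fix a primitive $\ell$ and $j\geq1$. There is an open subgroup $G'\supset G_{2j+2}$ with the following property. For all $n\gg0$ there are a finite extension $L/\mathbb Q_p(\zeta_{p^j})$ and a compact $G'$-stable $\mathcal O_L$-submodule $E'\subset\Pi^\circ\otimes\mathcal O_L$ such that the Banach space $\Pi'=E'[1/p]$, with unit ball $E'$, satisfies:*

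1. *$\Pi'$ is an analytic representation of $G'$.*
2. *$\Pi'$ contains every vector of $\Pi_L$ of frequency $(\ell,j,n)$.*
3. *Let $R$ be a Banach $L$-algebra and $\theta\in\mathfrak g\otimes R$. If $\ell(\theta)\in R^\times$ and $\|\theta/\ell(\theta)\|<p^j$, then $\theta$ is surjective on $\Pi'\widehat\otimes_LR$.*

*Proof.* Choose a basis $\xi_1,\dots,\xi_d$ of $\mathfrak L$ with $\ell(\xi_1)=1$ and $\ell(\xi_i)=0$ for $i\ge2$. Put
$$\eta_1=p^{2j+2}\xi_1,\qquad \eta_i=p^{j+2}\xi_i\quad(i\geq2).$$
The lattice $\mathfrak L'$ that they span satisfies $[\mathfrak L',\mathfrak L']\subset p^2\mathfrak L'$. So $G'=\exp\mathfrak L'$ is uniform, with ordered basis $\gamma_i=\exp\eta_i$.

Put $m=n-j-2$, $L=\mathbb Q_p(\zeta_{p^m})$, $\varpi=\zeta_{p^m}-1$ and $e=[L:\mathbb Q_p]$. Put $b_i=\gamma_i-1$ and $x_i=b_i/\varpi$, and let
$$\mathcal D=\Big\{\sum_\alpha c_\alpha x_1^{\alpha_1}\cdots x_d^{\alpha_d}\ :\ c_\alpha\in\mathcal O_L,\ c_\alpha\to0\Big\}.$$
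By [ST, Theorem 4.5], $\mathcal D$ is the unit ball of a Banach algebra containing $\Lambda=\mathbb Z_p[[G']]$, and $\mathcal D/\varpi=\mathbb F_p[x_1,\dots,x_d]$ is commutative.

*Step 1. A graded reduction.* The dual $\mathcal M=\operatorname{Hom}(\Pi^\circ,\mathbb Z_p)$ is a finitely generated right $\Lambda$-module without $p$-torsion. Write $\mathcal M=\Lambda^s/\mathcal R$, so that $\mathcal R/p\subset(\Lambda/p)^s$. Filter the latter by the powers of the maximal ideal, and give $\mathcal R/p$ the induced filtration.

Choose finitely many $f_k\in\mathcal R$ whose initial forms $\sigma_k$, of degrees $d_k$, generate $\operatorname{gr}(\mathcal R/p)$. Choose a set $J$ of pairs $(k,\alpha)$ such that the $\sigma_kx^\alpha$ form an $\mathbb F_p$-basis of $\operatorname{gr}(\mathcal R/p)$. Every element of $\mathcal R$ is then a convergent $\mathbb Z_p$-linear combination of the $f_kb^\alpha$ with $(k,\alpha)\in J$.

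None of these choices depends on $n$. Take $n$ so large that $e>\max d_k$. Then $f_kb^\alpha/\varpi^{d_k+|\alpha|}$ lies in $\mathcal D^s$ and reduces to $\sigma_kx^\alpha$. These elements therefore form an orthonormal basis of the closure $\overline{L\mathcal R}$ in $\mathcal D[1/p]^s$. Consequently
$$\mathcal M_m=\mathcal D^s/(\mathcal D^s\cap\overline{L\mathcal R})$$
is a complete torsion-free $\mathcal D$-module, and $\mathcal M_m/\varpi=\operatorname{gr}(\mathcal M/p)$ is a *graded* $\mathbb F_p[x_1,\dots,x_d]$-module.

Let $E=\operatorname{Hom}_{\mathcal O_L}(\mathcal M_m,\mathcal O_L)$, with its weak topology. It is a compact left $\mathcal D$-module, and it embeds continuously in $\Pi^\circ\otimes\mathcal O_L$. A vector $v\in\Pi_L$ lies in $E[1/p]$ if the set of all $x^\alpha v$ is bounded.

*Step 2. The symbol of $\eta_1$.* We have $\eta_i=\sum_{k\geq1}(-1)^{k-1}\varpi^kx_i^k/k$. The valuation of $\varpi^k/k$ is minimal exactly for $k=p^{m-1}$ and $k=p^m$. Put $\kappa=\varpi^{p^{m-1}}/p^{m-1}$. Then $\eta_i/\kappa\in\mathcal D$ for all $i$, and
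$$\eta_1/\kappa\equiv x_1^{p^{m-1}}u\pmod{\varpi\mathcal D},\qquad u=c+c'x_1^e,\quad c,c'\in\mathcal O_L^\times .$$
Multiplication by $u$ is injective on the graded module $\mathcal M_m/\varpi$, as one sees from lowest degree terms. So it is a split injection of $\mathcal O_L$-modules on $\mathcal M_m$. Dually, $uE=E$.

*Step 3. The module $E'$.* Put $E'=\bigcap_kx_1^kE$. It is compact, hence $\varpi$-adically complete.

Let $v\in E'$. The sets $\{w\in x_1^kE:uw=v\}$ are non-empty, compact and decreasing in $k$. Hence $uE'=E'$. In the same way $x_1E'=E'$.

Next we show that $E'$ is stable under $\mathcal D$. For $\delta\in\mathcal D$ we have
$$\delta\,x_1^{k+r}=\sum_i\binom{k+r}{i}x_1^{k+r-i}\,\delta_i,\qquad\delta_i=(-\operatorname{ad}x_1)^i\delta\in\varpi^i\mathcal D .$$
So $\delta E'\subset x_1^kE+\varpi^rE$ for all $k$ and $r$. Since $x_1^kE$ is closed, $\delta E'\subset E'$. The map $G'\to\mathcal D^\times$ is continuous, and (1) follows.

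By Step 2, $\eta_1/\kappa$ is surjective on $E'/\varpi$, hence on $E'$. Let $\varsigma:E'\to E'$ be an $\mathcal O_L$-linear right inverse. An element $\theta$ as in (3) is a unit multiple of $\eta_1+\sum_{i\geq2}a_i\eta_i$, with $\|a_i\|<1$. The operator
$$\kappa^{-1}\Big(\eta_1+\sum a_i\eta_i\Big)\varsigma=1+\sum a_i(\eta_i/\kappa)\varsigma$$
is invertible. This proves (3).

*Step 4. Vectors of frequency $(\ell,j,n)$.* Let $P$ be such a vector. It is fixed by all the $\gamma_i^{p^m}$, hence by the normal subgroup $G'_m=\exp(p^m\mathfrak L')$ of $G'$. Moreover $\gamma_1^{p^{m-1}}P=\zeta_pP$. So $P$ is a sum of $\gamma_1$-eigenvectors $P'\in\Pi_L^{G'_m}$ whose eigenvalues are primitive $p^m$-th roots of unity.

The space $\Pi_L^{G'_m}$ is finite dimensional, and each $x_i$ acts on it diagonalizably with integral eigenvalues. Hence $P'\in E[1/p]$. Finally, $x_1$ multiplies $P'$ by a unit, so $P'\in E'[1/p]$. This proves (2). ∎

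## 4. Horizontal subbundles attached to points of high level

The aim of this section is to prove Theorem 1.1.6. Throughout, we fix $\iota$, assume Condition 2.4.1, and let $\ell$ be a limit frequency of $M$.

### 4.1. The completed Kummer extension

Fix a geometric point $\tilde y_0$ above $y_0$. Let $\overline\kappa$ be the algebraic closure of its completed residue field, let $I$ be its inertia group, and let $\overline I\subset G$ be the image of $I$. Put $\Phi=A(\overline\kappa)/\widehat A(\overline\kappa)$. This group is $p$-divisible, and $T_p\Phi=T/T^0$.

The group $I$ acts trivially on $\Phi$. Indeed, $|\overline\kappa^\times|=|C^\times|$. So by Raynaud's uniformization [BL], every point of $A(\overline\kappa)$ is the sum of an integral point of the semi-abelian model and a $C$-point of the split torus. Inertia fixes the second summand and the reduction of the first.

Let $\widetilde A=\varprojlim_{[p]}A(X^{\rm univ})$ be the group of $p$-division sequences over the universal cover of $X$. Put $\widetilde\Phi=\varprojlim_{[p]}\Phi$. We write $\operatorname{red}$ for the maps to $\Phi$ and $\widetilde\Phi$ defined by $\tilde y_0$.

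We enlarge $M$ in order to remove its $p$-torsion and to split its reduction. Let $M'$ be the group of triples $(Q,a,b)$, where

- $Q\in M$;
- $a:G\to\widetilde A$ is locally constant and lifts $g\mapsto gQ$;
- $b:\overline I\backslash G\to\widetilde\Phi$ is locally constant and lifts $g\mapsto\operatorname{red}(gQ)$.

The group $G$ acts on $a$ and $b$ by right translation. Then $M'$ is a smooth $G$-module without $p$-torsion, and there is an exact sequence
$$0\to C^\infty(G,T)\oplus C^\infty(\overline I\backslash G,T/T^0)\to M'\to M\to0 .$$
By Kummer theory, $M/p$ embeds in $H^1(X_\infty,A[p])$. The $G$-invariants of this group are finite, by Hochschild–Serre. Hence $(M'/p)^G$ is finite, and §3.2 applies to the $p$-adic completion $\Pi^\circ$ of $M'$.

Let $\widetilde M'$ be the group of pairs $((Q,a,b),\hat Q)$ with $\hat Q\in\widetilde A$ above $Q$. It is an extension of $M'$ by $T$, with an action of $\pi_1(X)$. Completing and inverting $p$ gives an extension of Banach representations of $\pi_1(X)$,
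$$0\to V\to\widetilde\Pi\to\Pi\to0 .$$
The formula $((Q,a,b),\hat Q)\mapsto\operatorname{red}(\hat Q)-b(1)$ defines a continuous $I$-invariant map
$$f:\widetilde\Pi\to V/V^0\tag{4.1}$$
which extends the projection of $V$. Translating by $\pi_1(X)$ gives such a map at every geometric point above $y_0$.

### 4.2. Construction of the subbundles

The locus in $\varprojlim X_n^{\rm an}$ where $|\ell(\theta)|>p^{-j}\|\theta\|$ is open, and does not depend on the trivialization of $\Omega^1$. It is stable under $G_j$, which acts trivially on $\mathfrak L/p^j$. So it is the preimage of an open set $\mathcal V_j\subset X_j^{\rm an}$. These loci increase with $j$, and their union is the locus $\ell(\theta)\neq0$.

**Proposition 4.2.1.** *For every $j\geq1$ there are an integer $n_j\ge j$ and a horizontal subbundle $\mathcal H_j\subset H$, defined on the preimage $\mathcal U_j\subset X_{n_j}^{\rm an}$ of $\mathcal V_j$, such that:*

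1. *$\mathcal H_j$ is non-zero on every connected component of $\mathcal U_j$;*
2. *$\mathcal H_j\subset H^0$ at every point of $\mathcal U_j$ above $y_0$.*

*Proof.* Let $\mathfrak h=\operatorname{Lie}\overline I$. Choose $n\geq 2j+2$ so that Proposition 3.2.1 applies, so that $\exp(p^n(\mathfrak h\cap\mathfrak L))\subset\overline I$, and so that $M\otimes L$ contains a non-zero vector of frequency $(\ell,j,n)$. Since $M'$ is smooth, this vector lifts to a vector $P\in M'\otimes L$ of the same frequency. Put $n_j=n+j$, so that $P$ is fixed by $G_{n_j}\subset G'$.

We write $V_P$, $H_P$ and $\omega_P$ for the objects attached in §2.3 to the image of $P$ in $M\otimes L$. The pullback of $\widetilde\Pi_L$ along $P$ is $V_P$, which is non-split. So $P$ has non-zero image in $\Pi_L$, and $V_P\subset\widetilde\Pi_L$ is the preimage of the line $LP$.

Let $\widetilde\Pi'\supset V_P$ be the preimage of $\Pi'$, viewed as a Banach extension of $\Pi'$ by $V_L$. It is an analytic representation of $\pi_1(X_{n_j})$. Indeed, $\Pi'$ is analytic, and the extension cocycle tends to zero uniformly on the compact set $E'$.

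*Step 1. Distinguished lifts of $P$.* For a geometric point $\tilde y$ above a type 2 point of $\mathcal U_j$, put
$$\mathcal A(\tilde y)=\operatorname{HT}\Big(\big(V_P\otimes_L C(\tilde y)\big)\cap\theta\big(\widetilde\Pi'\widehat\otimes_L C(\tilde y)\big)\Big)\subset\omega_P\otimes C(\tilde y).$$
By Proposition 3.2.1, $P$ lies in the image of $\theta$ on $\Pi'\widehat\otimes C(\tilde y)$. Hence $\mathcal A(\tilde y)\neq0$.

We claim that these spaces are the fibres of a subbundle $\mathcal A\subset\omega_P$ on $\mathcal U_j$. Work on an affinoid $Y\subset\mathcal U_j$ with a toric chart. There $\ell(\theta)$ is a unit of $\widetilde R$, and $\|\theta/\ell(\theta)\|<p^j$ by compactness. Write $\bar w$ for the image in $\Pi'\widehat\otimes\widetilde R$ of an element $w$. By Proposition 3.2.1(3), the equivariant map
$$(\widetilde\Pi'\oplus L)\widehat\otimes_L\widetilde R\to\Pi'\widehat\otimes_L\widetilde R,\qquad(w,c)\mapsto\theta\bar w-cP,$$
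is surjective. By Lemma 2.2.2 it is split surjective on Sen modules, after passing to a finite étale cover of $Y$. Its kernel $Z$ on Sen modules therefore commutes with base change to $C(\tilde y)$.

The map $(w,c)\mapsto\operatorname{HT}(\theta w)$ is equivariant, so it sends $Z$ into $\omega_P\otimes R_m$. The saturation of its image is a subbundle on a finite étale cover of $Y$, with fibres $\mathcal A(\tilde y)$. These fibres are defined intrinsically, so the subbundles descend and glue. This proves the claim.

*Step 2. Definition of $\mathcal H_j$.* Let $\mathcal B\subset H_P$ be the horizontal subbundle generated by $\mathcal A$, and put $\mathcal H_j=\mathcal B\cap H$. Suppose that $\mathcal H_j$ vanishes on some component. Then $\mathcal B$ has rank one there, so $\mathcal B=\mathcal A\subset\omega_P$. This contradicts Lemma 2.4.2(2), and (1) follows.

*Step 3. The points above $y_0$.* Let $\tilde y$ lie above $y_0$ and above $\mathcal U_j$. We write $I$, $\mathfrak h$ and $f$ for the translates attached to $\tilde y$. The condition imposed on $n$ is invariant under conjugation.

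By Lemma 2.2.3(1), the map (4.1) satisfies $f\circ\theta=0$ at $\tilde y$. So
$$\mathcal A(\tilde y)\subset\operatorname{HT}\big(\ker(f|_{V_P})\otimes C(\tilde y)\big).\tag{4.2}$$

We now identify this kernel. By Lemma 2.2.3(2), $\theta(\tilde y)\in\mathfrak h\otimes C(\tilde y)$. Since $|\ell(\theta)|>p^{-j}\|\theta\|$ at $\tilde y$, there is $\xi\in\mathfrak h\cap\mathfrak L$ with $\ell(\xi)\notin p^j\mathbb Z_p$. A lift $\sigma\in I$ of $\exp(p^n\xi)$ then multiplies $P$ by a root of unity $\zeta\neq1$.

Write $P=\sum c_iP_i$ with $c_i\in L$ and $P_i\in M'^{\,G_{n_j}}$. Let $Q_i\in A(X_{n_j})$ be the image of $P_i$, and lift $P_i$ to $\hat P_i\in\widetilde M'$. Then
$$\hat P=(\zeta-1)^{-1}\sum c_i(\sigma-1)\hat P_i$$
lifts $P$ and is killed by $f$. Hence $\ker(f|_{V_P})=V^0_L+L\hat P$.

Since $I$ acts trivially on $\Phi$, each $(\sigma-1)\hat P_i$ gives a division sequence of $(\sigma-1)Q_i$ that lies in $\widehat A$ at $\tilde y$. The locus where all the sections $(\sigma-1)Q_i$ lie in $\widehat A$ is open. It is defined over a finite extension of $\mathbb Q_p$, and contains the image of $\tilde y$. Over this locus, division sequences inside $\widehat A$ define a sub-local system $V_P^0\subset V_P$, which is an extension of $L$ by $V_L^0$. Its stalk at $\tilde y$ is $\ker(f|_{V_P})$.

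Applying $D_{\rm dR}$ gives a horizontal subbundle $H_P^0\subset H_P$ with $H_P^0\cap H=H^0$. By (4.2) and the functoriality of $\operatorname{HT}$, we have $\mathcal A\subset H_P^0$ near the image of $\tilde y$. Hence $\mathcal B\subset H^0_P$ and $\mathcal H_j\subset H^0$ there. This proves (2). ∎

### 4.3. Propagation

The sets $\mathcal U_j$ need not be connected, and no compatibility is known between the different $\mathcal H_j$. We pass to a limit superior and use the maximum principle.

**Theorem 4.3.1.** *Assume Condition 2.4.1, and let $\ell$ be a limit frequency of $M$. Then $\ell(\theta_\iota)=0$.*

*Proof.* Let $y\in X^{\rm an}$ be of type 2 and let $j\geq N\geq1$. Consider the points of $X_{n_j}^{\rm an}$ that lie above both $y$ and $\mathcal V_N$. Let $\mathcal H_{j,N,y}$ be the smallest subspace of $H\otimes\kappa(y)$ whose pullback contains the germ of $\mathcal H_j$ at each of them. It is horizontal. Put
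$$\mathcal S_{N,y}=\bigcap_{j_0\geq N}\ \sum_{j\geq j_0}\mathcal H_{j,N,y},\qquad\mathcal S_y=\bigcup_N\mathcal S_{N,y}.$$
All the sums, intersections and unions here stabilize, by dimension.

By Proposition 4.2.1 we have $\mathcal S_{y_0}\subset H^0$, and $\mathcal S_y\neq0$ whenever $\ell(\theta)$ is non-zero at some point above $y$. We shall show that the $\mathcal S_y$ are the germs of an algebraic horizontal subbundle $\mathcal S\subset H_C$. Lemma 2.4.2(1) then gives $\mathcal S=0$. Since type 2 points are dense, $\ell(\theta)=0$.

*Step 1. Spreading out.* Fix $y$, and fix $N$ with $\mathcal S_y=\mathcal S_{N,y}$. Choose a connected open neighbourhood $\Omega$ of $y$ with two properties:

- each component of its preimage in $X_N^{\rm an}$ contains exactly one point above $y$;
- if that point lies in $\mathcal V_N$, then so does the whole component.

Let $\Omega'$ be the union of the components of the second kind. For $j\geq N$, let $\mathcal T_j\subset H|_\Omega$ be the smallest subbundle whose pullback contains $\mathcal H_j$ above $\Omega'$. The preimage of $\Omega'$ in $X_{n_j}^{\rm an}$ is finite étale over $\Omega$. So $\mathcal T_j$ is horizontal, its germ at $y$ is $\mathcal H_{j,N,y}$, and its germ at any type 2 point $y'\in\Omega$ lies in $\mathcal H_{j,N,y'}$.

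Hence $\mathcal S=\bigcap_{j_0}\sum_{j\geq j_0}\mathcal T_j$ is a horizontal subbundle on $\Omega$. Its germ at $y$ is $\mathcal S_y$, and its germ at $y'$ is contained in $\mathcal S_{y'}$.

*Step 2. The reverse inclusion.* Shrink $\Omega$ so that it lies in an affinoid $Y$ with a toric chart, and so that $\Omega\setminus\{y\}$ is a disjoint union of open discs and open annuli, each with exactly one end at $y$. Rescale the trivialization of $\Omega^1$ so that $\|\theta\|\le1$ on $Y$, and put $\phi=\ell(\theta)\in\widetilde R$.

Let $y'$ be a type 2 point in a component $B$ of $\Omega\setminus\{y\}$, and let $N'\geq1$. We show that $\mathcal S_{N',y'}\subset\mathcal S$. We may assume that some point of $\mathcal V_{N'}$ lies above $y'$. Then $c_0=p^{-N'}\|\theta(y')\|$ is positive, and $|\phi|>c_0$ at all points above both $y'$ and $\mathcal V_{N'}$.

Choose a coordinate $z$ on $B$ with $|z|<1$ and $|z|\to1$ towards $y$. If $B$ is a disc, put $r=0$. If $B$ is an annulus of inner radius $\rho$, choose an integer $r\geq0$ with $\rho^r<c_0|z(y')|^r$. In both cases put $c=c_0|z(y')|^r$, and choose $N''$ with $p^{-N''}<c$. Let $j\geq N''$ be so large that $\mathcal H_{j,N'',y}\subset\mathcal S_y$.

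Choose a finite étale cover $Y'\to Y$ that maps to $X_{n_j}^{\rm an}$ and carries a function $\phi'$ with $\|\phi-\phi'\|<c$. Let $B'\subset Y'$ be the preimage of $B$, and let $w\in B'$ lie above $y'$ and above $\mathcal V_{N'}$. Then $|\phi'z^r|>c$ at $w$. Let $Z$ be the connected component of $\{|\phi'z^r|>c\}\subset B'$ that contains $w$.

By the maximum principle, $Z$ is not relatively compact in $B'$. By the choice of $r$, it stays away from the inner end of $B$. So its closure contains a point $w_0$ above $y$. On the connected set $Z\cup\{w_0\}$ we have $|\phi|\geq c>p^{-N''}\|\theta\|$, so this set lies above $\mathcal V_{N''}$.

At $w_0$ we have $\mathcal H_j\subset\mathcal S$, by the choice of $j$. Both bundles are defined on a connected open set containing $Z\cup\{w_0\}$. So the inclusion also holds at $w$. Thus $\mathcal H_{j,N',y'}\subset\mathcal S$ for all large $j$. With Step 1, this shows that $\mathcal S_{y'}$ is the germ of $\mathcal S$ at $y'$.

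*Step 3. Classical points and cusps.* Every classical point of $X$ lies in an open disc on which $H$ is trivial. There each $\mathcal S_y$ is spanned by a subspace of the horizontal sections. By Steps 1 and 2 this subspace is locally constant in $y$. The type 2 points of a disc form a connected set, so it is constant. We obtain a horizontal subbundle $\mathcal S$ on all of $X^{\rm an}$.

On a small punctured disc around a point of $\overline X\setminus X$, with coordinate $z$, the connection $H$ is isomorphic to $(\mathcal O\otimes W,\ d+\mathcal N\,dz/z)$ with $\mathcal N$ nilpotent. Its horizontal subbundles are the $\mathcal O\otimes W'$ with $W'\subset W$ stable under $\mathcal N$. So $\mathcal S$ extends to a subbundle of the canonical extension of $H$ on $\overline X^{\rm an}$. It is algebraic by GAGA. ∎

**Corollary 4.3.2.** *If Condition 2.4.1 holds for every $\iota$, and $\mathfrak g_{\rm Sen}=\mathfrak g$, then $A(K_\infty)$ has finite rank.*

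*Proof.* Otherwise Lemma 3.1.2 gives a limit frequency $\ell\neq0$, independent of $\iota$. By Theorem 4.3.1 it vanishes on $\mathfrak g_{\rm Sen}$. ∎

## 5. Non-vanishing of Sen operators

It remains to check that $\mathfrak g_{\rm Sen}=\mathfrak g$ for the towers of the introduction. A single $\iota$ does not suffice in general, and we use the freedom to vary it.

### 5.1. Towers with enough Sen operators

We shall use the following observation twice. Let $F$ be a finite dimensional $\mathbb Q$-vector space, and let $\mathfrak a\subset F\otimes\mathbb C$ be a subspace with $\mathfrak a\cap F=0$. Then
$$\bigcap_\iota\iota(\mathfrak a)=0\quad\text{in }F\otimes\overline{\mathbb Q}_p .\tag{5.1}$$
Indeed, the intersection is stable under all field automorphisms of $\overline{\mathbb Q}_p$, so it is defined over $\mathbb Q$.

**Proposition 5.1.1.** *If every non-abelian simple quotient of $\mathfrak g$ is ramified or comes from an abelian variety, then $\mathfrak g_{\rm Sen}=\mathfrak g$.*

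*Proof.* Suppose not. Then $\mathfrak g/\mathfrak g_{\rm Sen}$ has a quotient $\mathfrak s$ that is one-dimensional or non-abelian simple. After a finite extension of $K$, we get a tower with Lie algebra $\mathfrak s$ and with $\theta_\iota=0$ for all $\iota$. We rule this out in three cases.

**Case of a ramified tower.** Choose a finite dimensional representation $W$ that is faithful on $\mathfrak s$. Theorem 2.2.1 holds in the logarithmic setting [RC1]. We apply it to a disc around a point with infinite inertia, with a local parameter as chart. The fibre of the Sen module at the centre is $W\otimes C$, on which $\Gamma$ acts through inertia. So the residue of $\theta_W$ is the logarithm of the local monodromy, which is non-zero. Hence $\theta_W\neq0$ on the punctured disc.

**Case of an unramified $\mathbb Z_p$-tower.** Such a tower is given by a non-zero $\chi\in H^1(\overline X,\mathbb Q_p)$. Up to sign, $\theta_\iota$ is the image of $\chi$ under the Hodge–Tate map to $H^0(\overline X,\Omega^1)\otimes_\iota C$. Let $W$ be the space of classes killed by this map for all $\iota$.

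Let $J$ be the Jacobian of $\overline X$, and let $k_0\subset\mathbb C$ be a finitely generated field over which $\overline X$ and the endomorphisms of $J$ are defined. The space $W$ is stable under $\operatorname{Aut}(\mathbb C/k_0)$. By Faltings' semisimplicity and isogeny theorems [Fa], it is the image of an idempotent $\varepsilon\in\operatorname{End}(J)\otimes\mathbb Q_p$.

The Hodge–Tate map commutes with $\operatorname{End}(J)$ and is surjective after tensoring with $C$. So $\varepsilon\in\iota(\mathfrak a)$ for all $\iota$, where $\mathfrak a\subset\operatorname{End}(J)\otimes\mathbb C$ is the annihilator of $H^0(\overline X,\Omega^1)$. As $\operatorname{End}(J)$ acts faithfully on that space, (5.1) gives $\varepsilon=0$. So $W=0$, a contradiction.

**Case of a division tower.** Suppose that $\mathfrak s$ comes from $B$. After a finite extension of $K$, we may assume that the algebraic monodromy group of $H_1(B,\mathbb Q)$ is connected. It is semisimple, and is normal in the generic Mumford–Tate group [De, An]. Let $\mathfrak m$ be its Lie algebra. The Lie algebra of the division tower is $\mathfrak m\otimes\mathbb Q_p$.

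Put $F=\operatorname{End}_{\mathfrak m}(\mathfrak m)$, a product of number fields. Then $\mathfrak s=\varepsilon(\mathfrak m\otimes\mathbb Q_p)$ for a non-zero idempotent $\varepsilon\in F\otimes\mathbb Q_p$.

Let $F$ act on $\operatorname{End}H_1(B,\mathbb Q)$ by zero on the orthogonal complement of $\mathfrak m$. The generic Mumford–Tate group is connected, so it acts trivially on $F$. Thus the elements of $F$ are flat Hodge tensors. By the theorem of Blasius and Wintenberger [Bl], in the form of [Mo, §5.6], their étale and de Rham realizations correspond under the $p$-adic comparison isomorphism. Therefore $D_{\rm dR}(\mathfrak s)=\varepsilon\,\mathfrak m_{\rm dR}$ for every $\iota$.

For a de Rham local system, the Sen operator vanishes only if the Higgs field $\operatorname{gr}\nabla$ does; see [LZ, §§2–3] and [RC1, §3.5]. So $\varepsilon\in\iota(\mathfrak a)$ for all $\iota$, where $\mathfrak a\subset F\otimes\mathbb C$ is the annihilator of $\operatorname{gr}\nabla$ on $\mathfrak m_{\rm dR}$.

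By (5.1), the ideal $\mathfrak a$ must then meet $F$ non-trivially, so it contains a non-zero idempotent $\varepsilon_0\in F$. The polarized variation $\varepsilon_0\mathfrak m$ has a flat Hodge filtration. Its monodromy therefore preserves both a lattice and a definite form, and is finite. This is absurd, since it is Zariski dense in the adjoint group of $\varepsilon_0\mathfrak m$. ∎

### 5.2. Proofs of the main results

*Proof of Theorems 1.1.3 and 1.1.4.* After the reductions of §2.1, each simple factor of a degenerate abelian variety satisfies Condition 2.4.1(I) for every $\iota$. Theorem 1.1.4 now follows from Corollary 4.3.2 and Proposition 5.1.1. Theorem 1.1.3 is the special case $K_\infty=K(B[p^\infty])$. ∎

*Proof of Theorem 1.1.5.* We use a standard argument with traces of Frobenius, as in [Og]. Let $A_x$ be a fibre defined over a number field $k$, and put $g=\dim A$. Fix a prime $l>2g$. Enlarge $k$ so that it is Galois over $\mathbb Q$ and $A_x[l]$ is rational over it.

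Let $p>4g^2$ be a prime different from $l$ that splits completely in $k$, and suppose that $A_x$ has good reduction at all places above $p$. These primes have positive density. At each place above $p$, the trace $a$ of Frobenius satisfies $a\equiv2g\pmod l$ and $|a|\le2g\sqrt p<p$. So $a\neq0$, and hence $p\nmid a$. The reduction therefore has positive $p$-rank.

Every $\iota$ induces a place of $k$ above $p$. So Condition 2.4.1(II) holds for every $\iota$, and it is preserved by the reductions of §2.1. We conclude by Corollary 4.3.2 and Proposition 5.1.1. ∎
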